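\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Zeta functions of free nilpotent groups\\ -- failure of uniformity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Fl}{\mathbb{F}_\ell}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nor}{\triangleleft}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
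\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}
\maketitle

\begin{abstract}
Grunewald, Segal and Smith conjectured in 1988 that the subgroup and normal zeta functions of free nilpotent groups are uniform in the prime, and proved this in class at most~$2$. We show that in every class $c\geq3$, and for all large ranks, neither zeta function is even finitely uniform. This follows from a universality theorem. For primes $p$ in a fixed arithmetic progression, the number of $\Fp$-points of an {\sl arbitrary} scheme of finite type over $\Z$ is congruent, modulo a fixed prime, to a linear combination of coefficients of these zeta functions.
\end{abstract}

\section{Introduction and statement of results}

Let $G$ be a finitely generated, torsion-free nilpotent group. Write $a_m^{\leq}(G)$ for the number of its subgroups of index $m$, and $a_m^{\nor}(G)$ for the number of normal ones. For $*\in\{\leq,\nor\}$, Grunewald, Segal and Smith \cite{GSS} introduced the zeta function
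$$\zeta^*_G(s)=\sum_{m\geq1}a^*_m(G)m^{-s}=\prod_{p}\zeta^*_{G,p}(s),\qquad
\zeta^*_{G,p}(s)=\sum_{n\geq0}a^*_{p^n}(G)p^{-ns},$$
and showed that each local factor is rational in $p^{-s}$. One calls $\zeta_G^*(s)$ {\sl finitely uniform} if there is a finite list of functions $W\in\Q(X,Y)$ such that, for almost all $p$, the local factor is one of the $W(p,p^{-s})$. It is {\sl uniform} if one function suffices. (``Almost all'' means all but finitely many.)

In general, by work of du Sautoy and Grunewald \cite{duSG}, there are finitely many varieties $V_i$ and functions $W_i\in\Q(X,Y)$ with
\begin{equation}\label{denef}
\zeta^*_{G,p}(s)=\sum_i|V_i(\Fp)|\,W_i(p,p^{-s})\quad\text{for almost all }p.
\end{equation}
Which varieties are really needed is a basic question of the subject. Du Sautoy \cite{duSec} built a group of class $2$ whose zeta functions involve an elliptic curve. Voll computed normal zeta functions of class-$2$ groups whose Pfaffians are smooth plane curves \cite{Voll04} or curves with ordinary double points \cite{Voll03}.

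In these examples the variety is written into the presentation of the group. The free nilpotent group $F_{c,d}$ of class $c$ and rank $d$ has no such data, and it was conjectured in \cite[p.~188]{GSS} that {\sl $\zeta^{\leq}_{F_{c,d}}(s)$ and $\zeta^{\nor}_{F_{c,d}}(s)$ are uniform for all $c$ and $d$}. See also \cite[Conjecture~4.1]{VollGuide}, and \cite{duScount} for the link with the enumeration of finite $p$-groups. The conjecture holds for $c\leq2$ by \cite[Proposition~1.1 and Theorem~2]{GSS}; explicit results in class $2$ are in \cite{Voll05,SVV}.

Recently du Sautoy and Lee \cite{duSL} announced a counterexample for normal subgroups in class $8$. Their formula for $a^{\nor}_{p^{13}}(F_{8,2})$ involves the number of roots of a cubic modulo $p$. This coefficient is given by one of three polynomials in $p$, so their result leaves finite uniformity open. It also leaves open the classes $3\leq c\leq7$, and the subgroup zeta function in all classes $c\geq3$. We settle these questions.

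Call a function $f$ of the prime $p$ {\sl finitely polynomial} if there are $R_1,\dots,R_m\in\Q(X)$ with $f(p)\in\{R_1(p),\dots,R_m(p)\}$ for almost all $p$. If $f$ is integer-valued, the $R_i$ may be taken to be polynomials, because a rational function with integer values at infinitely many integers is a polynomial. The coefficients of a finitely uniform zeta function are finitely polynomial.

\begin{theorem}\label{nonuniform}
Let $c\geq3$ and $*\in\{\leq,\nor\}$. There are $n$ and $d_0$ such that, for every $d\geq d_0$, the function $p\mapsto a^*_{p^n}(F_{c,d})$ is not finitely polynomial. In particular, $\zeta^*_{F_{c,d}}(s)$ is not finitely uniform for $d\geq d_0$.
\end{theorem}

Thus, for either zeta function, the conjecture holds for all groups $F_{c,d}$ of class $c$ if and only if $c\leq2$. We deduce Theorem~\ref{nonuniform} from the following result.

\begin{theorem}\label{universal}
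Let $c\geq3$ and $*\in\{\leq,\nor\}$. Let $e>c$ be a prime, let $\ell\equiv1\bmod e$ be a prime which is sufficiently large in terms of $c$ and $e$, and let $p_0$ have order $e$ in $\Fl^\times$. For every scheme $V$ of finite type over $\Z$ there are finitely many integers $u_i$, $n_i\geq0$, $d_i\geq3$ such that
$$|V(\Fp)|\equiv\sum_i u_i\,a^*_{p^{n_i}}(F_{c,d_i})\mod\ell$$
for all primes $p\equiv p_0\bmod\ell$.
\end{theorem}

\begin{example}
For $c=3$ one may take $e=5$ and $\ell=1301$, for both zeta functions and for all $V$.
\end{example}

\begin{corollary}\label{nofinite}
Let $c\geq3$ and $*\in\{\leq,\nor\}$. No finite set of varieties $V_i$ yields a formula (\ref{denef}) for all the groups $F_{c,d}$, $d\geq1$, even if the $W_i$ and the excluded primes depend on $d$.
\end{corollary}

The ranks produced by the proof are very large, and we do not estimate them. Small groups such as $F_{3,3}$ are not covered.

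The difficulty in Theorem~\ref{nonuniform} is cancellation: a family of subgroups with a non-polynomial count may be compensated by other subgroups of the same index. In Section~\ref{method} we overcome this by counting, modulo $\ell$, the fixed points of $\ell$-groups of automorphisms. Subgroups fixed by wreath products of very different sizes have an index whose digits in base $\ell$ record many separate invariants. The model for this is the classical proof of Lucas' congruence for binomial coefficients. In Section~\ref{proofuniversal} we use these invariants to prescribe configurations of points in the projective plane, and prove Theorem~\ref{universal}. Theorem~\ref{nonuniform} and Corollary~\ref{nofinite} are proved in Section~\ref{proofnonuniform}.

The strategy of refuting a polynomiality conjecture by showing that the counts in question span all point counts is due to Belkale and Brosnan \cite{BB}. Like them, we end with von Staudt's constructions, which underlie Mn\"ev's universality theorem. Fixed points of a torus were used by Ray \cite{Ray} to control cancellation in his proof that the subring zeta function of $\Z^{10}$ is not uniform.

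\section{Counting fixed points of wreath products}\label{method}

Fix $c,*,e,\ell,p_0$ as in Theorem~\ref{universal}, with $\ell>(2c)^{e-1}$. Finitely many further primes $\ell$ will be excluded in Section~\ref{subgroups}. In this section and the next, $p$ is a prime with $p\equiv p_0\bmod\ell$, and congruences are modulo $\ell$ unless stated otherwise. Let $\M$ be the $\Fl$-span of the functions
$$p\mapsto a^*_{p^n}(F_{c,d})\bmod\ell\qquad(n\geq0,\ d\geq3).$$
We say that an integer-valued function of $p$ lies in $\M$ if its reduction does.

Since $\ell$ divides $1+p+\dots+p^{e-1}\leq(p+1)^{e-1}$, we have $p>c$. By a {\sl $*$-lattice} in a Lie algebra we mean a subalgebra of finite index if $*$ is $\leq$, and an ideal of finite index if $*$ is $\nor$. By the Lazard correspondence \cite{Lazard}, $a^*_{p^n}(F_{c,d})$ is the number of $*$-lattices of index $p^n$ in the free class-$c$ nilpotent $\Zp$-Lie algebra on $\Zp^d$.

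Let $\OO$ be the unramified extension of $\Zp$ of degree $e$, with Frobenius $\sigma$ and residue field $\Fq$. Note that $q=p^e\equiv1$. The group $P_0=\mu_\ell\leq\OO^\times$ acts by multiplication on the $\Zp$-module $U_0=\OO$. Inductively, the $\ell$-group $P_{k+1}=P_k\wr C_\ell$ acts on $U_{k+1}=U_k^{\ell}$. Thus $U_k$ consists of $\ell^k$ copies of $U_0$, and $P_k$ is the extension of $\mu_\ell^{\ell^k}$ by a Sylow $\ell$-subgroup of the symmetric group on the copies. In particular $P_k$ contains an $\ell^k$-cycle on the copies.

Let $r\geq3$, let $I$ be a finite set of {\sl colours}, and let $\bk=(k_i)_{i\in I}$ consist of positive integers. Let $L$ be the free class-$c$ nilpotent $\OO$-Lie algebra on
$$\Bigl(\Zp^r\oplus\bigoplus_{i\in I}U_{k_i}\Bigr)\otimes_{\Zp}\OO.$$
The group $P=\prod_iP_{k_i}$ acts linearly on $L$, and $\sigma$ acts through the second tensor factor. {\sl Invariant} will mean stable under $P\times\langle\sigma\rangle$. By Galois descent, invariant $*$-lattices of $L$ correspond to $P$-stable $*$-lattices over $\Zp$. Colength $n$ over $\OO$ corresponds to index $p^n$.

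Let $v_1,\dots,v_r$ be the standard basis of $\Zp^r$. Each copy of $U_0\otimes\OO$ has a basis $(\xi_j)_{j\in\Z/e}$ such that $\omega\in\mu_\ell$ acts on $\xi_j$ by $\omega^{p^j}$ and $\sigma\xi_j=\xi_{j+1}$. We call these basis elements {\sl letters}; each has a colour. A {\sl weight} is a formal sum $\gamma$ of at most $c$ letters, and its {\sl support} is the set of their colours. Giving the $v_i$ weight $0$ defines a grading $L=\bigoplus L_\gamma$. For $S\subseteq I$ let $L_S$ be the sum of the $L_\gamma$ with support $S$. For a submodule $H$ put $H_\gamma=H\cap L_\gamma$ and $H_S=H\cap L_S$. Set
$$w_\emptyset=1,\qquad w_S=e\prod_{i\in S}\ell^{k_i}\quad(S\neq\emptyset).$$

\begin{lemma}\label{weights}
Every invariant submodule $H$ of $L$ is the direct sum of the $H_\gamma$. The orbit of a weight with support $S$ has size divisible by $w_S$.
\end{lemma}

\begin{proof}
The product of all the groups $\mu_\ell$ has order prime to $p$ and acts on each $L_\gamma$ by a character. We show that distinct weights have distinct characters. Suppose that two weights have the same character. Fix a copy of $U_0$, and let $m_j$ be the difference of the multiplicities of its letter $\xi_j$ in the two weights. Then $\sum m_jp_0^j\equiv0$. So the algebraic integer $\sum m_j\exp(2\pi\sqrt{-1}\,j/e)$ has norm divisible by $\ell$. This norm is at most $(2c)^{e-1}<\ell$, hence zero. As $e$ is prime, all $m_j$ are equal, and as $e>c$, they vanish.

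Now let $S\neq\emptyset$. Together with one $\ell^{k_i}$-cycle for each $i\in S$, the element $\sigma$ generates an abelian group of order $w_S$. A non-trivial element of this group permutes the letters of some colour in $S$ in cycles which all have length at least $e>c$. It therefore fixes no weight with support $S$.
\end{proof}

So an invariant $*$-lattice $H$ has a {\sl type} $\bn=(n_S)_{S\subseteq I}$, consisting of the non-negative integers
$$n_S=\operatorname{length}_{\OO}(L_S/H_S)/w_S.$$
Let $N_{r,\bk}(\bn)$ be the number of invariant $*$-lattices of type $\bn$. It is a function of $p$.

\begin{lemma}\label{stable}
Let $i\in I$, and assume that $n_S<\ell^{k_i}$ for all $S\ni i$. Then $N_{r,\bk}(\bn)$ does not change when $k_i$ is increased by $1$.
\end{lemma}

\begin{proof}
Put $k=k_i$, and form $L$ and the $w_S$ with $k+1$ in place of $k$. The letters of colour $i$ fall into $\ell$ {\sl blocks}, one for each summand of $U_{k+1}=U_k^\ell$. Let $J$ be the ideal spanned by the $L_\gamma$ for which $\gamma$ involves at least two blocks.

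Let $\gamma$ be such a weight, with support $S$. Apply the last argument in the proof of Lemma~\ref{weights}, using separate $\ell^k$-cycles in two of the blocks involved. This gives $\ell^{k-1}w_S$ weights in the orbit of $\gamma$ which involve the same set of blocks as $\gamma$. That set has $\ell$ distinct cyclic shifts, since $c<\ell$. So the orbit has at least $\ell^kw_S$ elements. As $n_S<\ell^k$, every invariant $H$ of type $\bn$ contains $L_\gamma$, and hence contains $J$.

We have $L/J=L^0\oplus L^1\oplus\dots\oplus L^\ell$, where $L^0$ involves no block and $L^j$ involves exactly the $j$-th. Here $[L^j,L^{j'}]=0$ for distinct $j,j'\geq1$, and $L^0\oplus L^1$ is the algebra for the original $\bk$. By Lemma~\ref{weights}, $H/J=\bigoplus_j H^j$ accordingly. The cyclic shift of the blocks fixes $L^0$ pointwise and determines $H^2,\dots,H^\ell$ from $H^1$. Hence $H\mapsto H^0\oplus H^1$ is a bijection onto the invariant $*$-lattices of type $\bn$ in $L^0\oplus L^1$.
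\end{proof}

We write $N_r(\bn)$ for the common value of $N_{r,\bk}(\bn)$ over all $\bk$ such that $\ell^{k_i}>n_S$ whenever $i\in S$. The next result is what rules out cancellation.

\begin{proposition}\label{digits}
For all $r$, $I$ and $\bn$, the function $N_r(\bn)$ lies in $\M$.
\end{proposition}

\begin{proof}
We use induction on $|I|$. If $I=\emptyset$, then $N_r(n)=a^*_{p^n}(F_{c,r})$. Assume the claim for $I$ and all $r$. Add a new colour $o$, and write $S^+=S\cup\{o\}$ for $S\subseteq I$. Let $\bm$ be a type for $I^+$. We use a second induction, on $\|\bm\|=\sum_{S\subseteq I}m_{S^+}$.

Choose $k\geq1$ such that $\ell^k$ exceeds all entries of $\bm$. Put $t_\emptyset=e\ell^k$ and $t_S=\ell^k$ for $S\neq\emptyset$. Define a type $\bn$ for $I$ by $n_S=m_S+t_Sm_{S^+}$. Then choose $\bk=(k_i)_{i\in I}$ such that each $\ell^{k_i}$ exceeds all entries of $\bn$. None of these choices depends on $p$.

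Identify $\Zp^{r+e\ell^k}$ with $\Zp^r\oplus U_k$. The $\ell$-group $P_k$ then acts on the finite set counted by $N_{r+e\ell^k,\bk}(\bn)$. Its fixed points are invariant $*$-lattices for the colours $I^+$, and $w_{S^+}=t_Sw_S$. Therefore
\begin{equation}\label{lucas}
N_{r+e\ell^k,\bk}(\bn)\equiv\sum_{\bm'}N_{r,(\bk,k)}(\bm'),
\end{equation}
where $\bm'$ runs over the types with $m'_S+t_Sm'_{S^+}=n_S$ for all $S\subseteq I$.

Since $m_S<t_S$, each such type satisfies $m'_{S^+}\leq m_{S^+}<\ell^k$. All its entries are smaller than every $\ell^{k_i}$. Thus (\ref{lucas}) reads $N_{r+e\ell^k}(\bn)\equiv\sum N_r(\bm')$. The left side lies in $\M$ by the first induction. Every $\bm'\neq\bm$ has $\|\bm'\|<\|\bm\|$, so its term lies in $\M$ by the second. Hence $N_r(\bm)\in\M$.
\end{proof}

\section{Proof of Theorem~\ref{universal}}\label{proofuniversal}

We now take $r=3$ and use only types with entries at most $3$, so we may take all $k_i=1$. Then the stabiliser of a non-zero weight $\gamma$ acts on $L_\gamma$ by scalars. Hence the components of non-zero weight of an invariant submodule may be chosen freely, for one weight in each orbit. We always take
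$$n_S=0\ \text{ for }|S|\geq3,\qquad
n_\emptyset=\begin{cases}3&\text{if $*$ is $\nor$},\\0&\text{if $*$ is $\leq$}.\end{cases}$$
We abbreviate $n_i=n_{\{i\}}$ and $n_{ij}=n_{\{i,j\}}$, and similarly for other subscripts.

Fix $H_\emptyset$. Let $\X_n$ be the set of invariant $*$-lattices for a single colour $1$ which have this $H_\emptyset$ and $n_1=n$. For two such lattices $x,y$, let $b_m(x,y)$ be the number of invariant $*$-lattices for two colours which restrict to $x$ and $y$ and have $n_{12}=m$. Clearly $b_0=1$. The conditions on a $*$-lattice are $[H_S,H_{S'}]\subseteq H_{S\cup S'}$ for subalgebras and $[H_S,L_{S'}]\subseteq H_{S\cup S'}$ for ideals. They are void if $|S\cup S'|\geq3$. Proposition~\ref{digits} therefore gives
\begin{equation}\label{graphsum}
N_3(\bn)=\sum_{H_\emptyset}\ \sum_{(x_i)\in\prod\X_{n_i}}\ \prod_{\{i,j\}}b_{n_{ij}}(x_i,x_j)\ \in\M.
\end{equation}
We will view elements of $\X_2$ and $\X_3$ as points and lines of a plane, and extract the incidence relation from the functions $b_m$.

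We use Lazard's elimination theorem \cite[Chapter~0]{Reut} in the following form. For a letter $\xi$, the module $L_\xi$ has the basis
$$[v_{i_1},[v_{i_2},\dots,[v_{i_m},\xi]\dots]]\qquad(0\leq m<c).$$
The $L_\xi$ generate the algebra $\bigoplus_{\gamma\neq0}L_\gamma$. For distinct letters $\xi,\eta$, the bracket identifies $L_{\xi+\eta}$ with $L_\xi\otimes L_\eta$ modulo terms of degree greater than $c$. (Degree means bracket length.)

Define linear maps $\eps,\hat\phi:L_\xi\to\Fq$, for $\phi\in\Fq^3$, by $\eps(\xi)=1$ and $\hat\phi([v_i,\xi])=\phi_i$, with value $0$ on all other basis elements. For $x=H\in\X_n$ put
$$A_x=\{\phi\in\Fq^3\mid\hat\phi(H_{\xi_0})=0\}.$$
This does not depend on the copy of $U_0$ containing $\xi_0$. Using $\xi_j$ instead of $\xi_0$ gives $\sigma^jA_x$.

If $*$ is $\leq$, put $D=\Fq^3$. If $*$ is $\nor$, let $D\leq\Fq^3$ be the annihilator of the image of $H_\emptyset$ in $L_\emptyset/(pL_\emptyset+[L_\emptyset,L_\emptyset])=\bigoplus\Fq v_i$. In both cases $D$ is $\sigma$-stable, and $D=\Fq^3$ for exactly one $H_\emptyset$.

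\begin{lemma}\label{onecolour}
Let $n\geq1$ and $x=H\in\X_n$. Then $\eps(H_\xi)=0$ for all letters $\xi$, and $A_x$ is a subspace of $D$ of dimension at most $n-1$. Each subspace $A\leq D$ of dimension $n-1$ equals $A_x$ for exactly one $x\in\X_n$.
\end{lemma}

\begin{proof}
In both cases $H_\xi$ is an $L_\emptyset$-submodule of $L_\xi$. It is proper, since otherwise $H$ would contain all the $L_\xi$ and $n$ would be $0$. An element with $\eps\neq0$ generates the $L_\emptyset$-module $L_\xi$, so $\eps(H_\xi)=0$. Thus $L_\xi/H_\xi$ has length at least $1+\dim A_x$, and $\dim A_x\leq n-1$.

Equality forces $H_{\xi_0}$ to be the common kernel of $\eps$ and the $\hat\phi$ with $\phi\in A_x$. It also forces $H_\gamma=L_\gamma$ for all weights with at least two letters. Conversely, for any subspace $A$ this common kernel is an $L_\emptyset$-submodule, because $\hat\phi([v_i,u])=\phi_i\eps(u)$. The only further condition arises for ideals, and is $[H_\emptyset,L_\xi]\subseteq H_\xi$. The claims about $D$ follow, since for ideals $\hat\phi$ kills $[H_\emptyset,L_\xi]$ exactly when $\phi\in D$.
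\end{proof}

Now consider two colours. Call a weight {\sl mixed} if it involves both, and {\sl bilinear} if it is $\xi+\eta$ with $\xi$ of the first colour and $\eta$ of the second. Given lattices $x,y$ for the two colours and a bilinear weight $\gamma=\xi+\eta$, let $B_\gamma$ be the space of linear maps $L_\gamma\to\Fq$ which vanish on
$$[H_\xi,L_\eta]+[L_\xi,H_\eta]+[L_\emptyset,L_\gamma].$$

\begin{lemma}\label{twocolours}
(i) If $\gamma$ is mixed but not bilinear, then $L_\gamma$ is spanned by the $[L_{\gamma-\xi},L_\xi]$ with $\xi$ a letter and $\gamma-\xi$ mixed.

(ii) Let $x\in\X_2$ and $y\in\X_n$ with $n\geq1$. For the bilinear weight $\gamma=\xi_0+\eta_j$, the space $B_\gamma$ consists of the maps
$$f_{\beta,\phi}=\beta\,\eps\otimes\eps+\hat\phi\otimes\eps-\eps\otimes\hat\phi\qquad(\beta\in\Fq,\ \phi\in A_x\cap\sigma^jA_y).$$
\end{lemma}

\begin{proof}
(i) The module $L_\gamma$ is spanned by brackets of elements of the $L_\xi$. By the Jacobi identity, each is a combination of left-normed brackets starting with a prescribed factor. Prescribe a factor whose colour occurs no more often than the other colour. The other colour then occurs at least twice, so both colours survive deletion of the last factor.

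(ii) The maps $f_{\beta,\phi}$ are defined on $L_\gamma$ {\sl because $c\geq3$}. They kill $[L_\emptyset,L_\gamma]$, by the identity $\hat\phi([v_i,u])=\phi_i\eps(u)$. As $\eps$ kills $H_{\xi_0}$ and $H_{\eta_j}$, we have $f_{\beta,\phi}\in B_\gamma$ exactly when $\phi\in A_x\cap\sigma^jA_y$.

Let $f\in B_\gamma$. Since $f([u,[v_i,u']])=-f([[v_i,u],u'])$, the map $f$ is determined by the map $u\mapsto f([u,\eta_j])$ on $L_{\xi_0}/H_{\xi_0}$. This module has length at most $2$, so any product of two of the operators $\ad v_i$ kills it. The latter map is therefore of the form $\beta\eps+\hat\phi$, and $f=f_{\beta,\phi}$.
\end{proof}

For $x\in\X_2$ and $y\in\X_2\cup\X_3$ define
$$\nu(x,y)=\nu(y,x)=\sum_{j\in\Z/e}\dim(A_x\cap\sigma^jA_y)\in\{0,1,\dots,e\}.$$
The weights $\xi_0+\eta_j$ represent the $e$ orbits of bilinear weights. As $q\equiv1$, the number of lines in an $\Fq$-vector space is congruent to its dimension. Hence
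\begin{equation}\label{incidence}
\sum_{j\in\Z/e}|\mathbb{P}(B_{\xi_0+\eta_j})|\equiv e+\nu(x,y).
\end{equation}

\begin{proposition}\label{graphs}
For $n=2,3$ there are subsets $\Y_n\subseteq\X_n$, containing all $x$ with $\dim A_x=n-1$, which have the following property. For every finite simple graph with vertex labels $n_i\in\{2,3\}$ in which each edge has an endpoint labelled $2$,
\begin{equation}\label{nusum}
\sum_{H_\emptyset}\ \sum_{(x_i)\in\prod\Y_{n_i}}\ \prod_{\text{\rm edges }\{i,j\}}\nu(x_i,x_j)\ \in\M.
\end{equation}
\end{proposition}

We prove this separately for the two zeta functions.

\subsection{Normal subgroups}

Take $\Y_n=\X_n$. Let $x\in\X_2$ and $y\in\X_2\cup\X_3$. An ideal counted by $b_1(x,y)$ has $L_\gamma/H_\gamma\cong\Fq$ on one orbit of mixed weights, and contains all other mixed components. By Lemma~\ref{twocolours}(i), $\gamma$ is bilinear.

Write $H_\gamma=\ker f$ with $f:L_\gamma\to\Fq$. If $H$ is an ideal, then $L_\emptyset$ acts nilpotently, hence trivially, on $L_\gamma/H_\gamma$. So $H$ is an ideal if and only if $f\in B_\gamma$. By (\ref{incidence}),
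$$b_1(x,y)\equiv e+\nu(x,y).$$
Substituting $\nu\equiv b_1-eb_0$ writes (\ref{nusum}) as a linear combination of sums (\ref{graphsum}).

\subsection{Subgroups}\label{subgroups}

Here $H_\emptyset=L_\emptyset$, and $\nu$ will come from the lattices counted by $b_2$ which do not contain $pL_{12}$. We first control those which do contain it, using the freeness of subalgebras of free Lie algebras.

Work with two colours. Filter $\bar L=L/pL$ by its lower central series, and give subquotients the induced filtrations. The {\sl Hilbert series} of a subquotient $Z$ is $\sum_m\dim(\gr_mZ)t^m$. Let $K\supseteq\bar L_\emptyset$ be an invariant subalgebra of $\bar L$. Define polynomials $h_S=\sum_mh_{S,m}t^m$ and $g_K=\sum_mg_{K,m}t^m$ by requiring that
$$\bar L_S/K_S\ \text{ and }\ (K/[K,K])_{12}\quad\text{have Hilbert series}\quad w_Sh_S\ \text{ and }\ e\ell^2g_K.$$
By Lemma~\ref{weights} their coefficients are non-negative integers. Put
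$$\lambda_S=-\sum_mh_{S,m}\log(1-t^m).$$
Its coefficients in degrees at most $c$ are $\ell$-integral.

\begin{lemma}\label{schreier}
The polynomial $g_K$ is determined by $h_1,h_2,h_{12}$, independently of $p$. If $h_{12}=0$, then
$$g_K\equiv e\bigl((3t-1)\lambda_1\lambda_2+t\lambda_1+t\lambda_2\bigr)\mod(\ell,t^{c+1}).$$
\end{lemma}

\begin{proof}
Let $Z$ be a subalgebra of the free class-$c$ nilpotent Lie algebra of rank $d$ over a field, and let the quotient space have Hilbert series $\sum\delta_mt^m$. Let $\tilde Z$ be the preimage of $\gr Z$ in the free Lie algebra. By the Shirshov--Witt theorem \cite[Chapter~2]{Reut}, the graded subalgebra $\tilde Z$ is free on homogeneous generators. Let the series $G(t)$ count them by degree. The enveloping algebras of $\tilde Z$ and of the free Lie algebra have Hilbert series $1/(1-G)$ and $1/(1-dt)$. The Poincar\'e--Birkhoff--Witt theorem gives
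$$G=1-(1-dt)\prod_m(1-t^m)^{-\delta_m}.$$
Send each generator of degree at most $c$ to an element of $Z$ with that leading term, and the other generators to $0$. This homomorphism kills all terms of degree greater than $c$. It induces a filtered isomorphism $\gr Z\to Z$. So the Hilbert series of $Z/[Z,Z]$ is $G$ modulo $t^{c+1}$.

Apply this to $Z=\bigoplus_{S\subseteq R}K_S$ for each $R\subseteq\{1,2\}$, with $d=3+e\ell|R|$. Put $\Pi_S=\exp(w_S\lambda_S)$. Inclusion--exclusion yields, modulo $t^{c+1}$,
$$e\ell^2g_K=-\sum_{R\subseteq\{1,2\}}(-1)^{|R|}\bigl(1-(3+e\ell|R|)t\bigr)\prod_{S\subseteq R}\Pi_S.$$
This proves the first claim. If $h_{12}=0$, the right side is
$$(3t-1)(\Pi_1-1)(\Pi_2-1)+e\ell t\,(2\Pi_1\Pi_2-\Pi_1-\Pi_2).$$
Now use $\Pi_i\equiv1+e\ell\lambda_i$ modulo $(\ell^2,t^{c+1})$.
\end{proof}

A {\sl descendant of depth $m$} of $K$ is an invariant subalgebra $K'\subseteq K$ of codimension $me\ell^2$ which differs from $K$ only in mixed weights.

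\begin{lemma}\label{descendants}
The number of descendants of depth $1$ is congruent to $g_K(1)$. The number of descendants of depth $2$ is determined modulo $\ell$ by $h_1,h_2,h_{12}$, independently of $p$.
\end{lemma}

\begin{proof}
As $K$ is nilpotent, $K'+[K,K]$ is proper for every proper subalgebra $K'$. So the descendants of depth $1$ contain $[K,K]$. They correspond to hyperplanes in $(K/[K,K])_\gamma$, where $\gamma$ runs over representatives of the orbits of mixed weights. The quotient $K/K'$ lies in degree $m$ if the hyperplane contains step $m+1$ of the filtration but not step $m$. Since $q\equiv1$, the number of such $K'$ is congruent to $g_{K,m}$. This proves the first claim.

For these $K'$ the polynomial $h_{12}$ is replaced by $h_{12}+t^m$. By Lemma~\ref{schreier} and the first claim, the number of chains $K\supset K'\supset K''$ with steps of depth $1$ is thus determined modulo $\ell$.

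Let $K''$ have depth $2$. If it does not contain $[K,K]$, it lies in exactly one chain, with $K'=K''+[K,K]$. Otherwise it lies in $2$ or in $q+1\equiv2$ chains. The number of $K''$ of the second kind is congruent to $\binom{g_K(1)}{2}$, because Gaussian binomial coefficients at $q$ are congruent to ordinary ones. Subtracting this from the number of chains gives the second claim.
\end{proof}

Given lattices $x,y$ for the two colours, let $K(x,y)$ be the image in $\bar L$ of $x+y+L_{12}$. The lattices counted by $b_m(x,y)$ which contain $pL_{12}$ correspond to the descendants of depth $m$ of $K(x,y)$. For $m=1$ there are no others.

Write $h_x=\sum h_{x,m}t^m$ and $\lambda_x$ for the series $h_1$ and $\lambda_1$ of $K(x,y)$; they depend only on $x$. If $x\in\X_n$ with $n\geq1$, then $h_{x,1}=1$ by Lemma~\ref{onecolour}. Moreover $h_x(1)\leq n$, with equality exactly when $x\supseteq pL_1$. Define
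$$\Y_n=\{x\in\X_n\mid h_x=t+(n-1)t^2\}\qquad(n=2,3).$$
By the proof of Lemma~\ref{onecolour}, this set contains all $x$ with $\dim A_x=n-1$.

We show that the sums in (\ref{graphsum}) may be restricted to the $\Y_n$. The sets $\X_0=\{z_0\}$ and $\X_1=\{z_1\}$ are singletons, with $\lambda_{z_0}=0$ and $\lambda_{z_1}=-\log(1-t)$. Write $\langle F\rangle$ for the sum of the coefficients of a series $F$ in degrees at most $c$. Lemmas~\ref{schreier} and \ref{descendants} give
\begin{equation}\label{probe}
b_1(x,z_0)+b_1(x,z_1)\equiv e\langle t\lambda_{z_1}\rangle+e\sum_mh_{x,m}\theta_m,
\end{equation}
where $\theta_m=\langle-\kappa\log(1-t^m)\rangle$ and
$$\kappa=2t+(3t-1)\lambda_{z_1}=t+\sum_{m\geq2}\Bigl(\frac3{m-1}-\frac1m\Bigr)t^m.$$
All coefficients of $\kappa$ in positive degree are positive. As $c\geq3$, it follows that $\theta_2>\theta_m\geq0$ for $m\geq3$. So for $x\in\X_n\setminus\Y_n$ the rational number
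$$(n-1)\theta_2-\sum_{m\geq2}h_{x,m}\theta_m$$
is positive. It belongs to a finite set of positive rationals depending only on $c$. {\sl We require that $\ell$ divide none of their numerators.} (For $c=3$ the set is $\{1,2\}$, so there is no new condition.)

The left side of (\ref{probe}) now takes one value modulo $\ell$ on $\Y_n$, independent of $p$, and does not take this value elsewhere on $\X_n$. So the indicator function of $\Y_n$ is a fixed polynomial over $\Fl$ in $b_1(x,z_0)$ and $b_1(x,z_1)$. A factor $b_1(x_i,z_0)$ or $b_1(x_i,z_1)$ is inserted into (\ref{graphsum}) by adding a colour $j$ with $n_j=0$ or $1$, with $n_{ij}=1$, and with all other new entries $0$. Hence (\ref{graphsum}) remains in $\M$ when $\X_2,\X_3$ are replaced by $\Y_2,\Y_3$.

\begin{lemma}\label{btwo}
For $n=2,3$ there is a constant $C_n$, independent of $p$, such that $b_2(x,y)\equiv C_n+\nu(x,y)$ for all $x\in\Y_2$ and $y\in\Y_n$.
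\end{lemma}

\begin{proof}
By Lemma~\ref{descendants}, the lattices containing $pL_{12}$ contribute a constant. Any other lattice has $L_\gamma/H_\gamma\cong\OO/p^2$ on one orbit of mixed weights, and contains all other mixed components. We have $pL_\xi\subseteq H_\xi$ for all letters $\xi$. If $\gamma$ were not bilinear, Lemma~\ref{twocolours}(i) would give $pL_\gamma\subseteq H_\gamma$. So $\gamma=\xi+\eta$.

Write $H_\gamma=\ker f$ for a surjection $f:L_\gamma\to\OO/p^2$, which is unique up to a unit. Since $\ad v_i$ is nilpotent, $H$ is a subalgebra if and only if
\begin{equation}\label{lift}
f([H_\xi,H_\eta])=0\quad\text{and}\quad f\circ\ad v_i=p\alpha_if\ \text{ for some }\alpha_i\in\Fq\quad(i=1,2,3).
\end{equation}
As $pL_\xi\subseteq H_\xi$ and $pL_\eta\subseteq H_\eta$, these conditions imply that the reduction $\bar f$ of $f$ modulo $p$ lies in $B_\gamma$.

Conversely, fix a non-zero $\bar f=f_{\beta,\phi}\in B_\gamma$. Lift $\beta$ and $\phi$ to $\OO/p^2$, and define $f$ by the formula of Lemma~\ref{twocolours}(ii), with $\eps$ and $\hat\phi$ now taking values in $\OO/p^2$. Then $f\circ\ad v_i=0$. The lifted maps $\eps$ and $\hat\phi$ are divisible by $p$ on $H_\xi$ and on $H_\eta$, so $f([H_\xi,H_\eta])=0$. Thus (\ref{lift}) has a solution reducing to $\bar f$.

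For fixed $\bar f$ the term $p\alpha_if$ depends only on $\alpha_i$. The solutions $f$ therefore form an affine space over $\Fq$, on which the $q$ units of $\OO/p^2$ congruent to $1$ modulo $p$ act freely. So the number of lattices belonging to a given line in $B_\gamma$ is a power of $q$, and hence congruent to $1$. Now apply (\ref{incidence}).
\end{proof}

Substituting $\nu\equiv b_2-C_nb_0$ completes the proof of Proposition~\ref{graphs}.

\subsection{Configurations of points}

Let $*$ be arbitrary again. For $x\in\Y_2$ and $y\in\Y_2\cup\Y_3$ we have
$$\sum_{x'\in\Y_2}\nu(x,x')\nu(x',y)=e\,\nu(x,y).$$
Indeed, both sides vanish if $A_x=0$. Otherwise, for each $j$ there is exactly one $x'$ with $\sigma^jA_{x'}=A_x$, and it satisfies $\nu(x',y)=\nu(x,y)$.

So subdividing an edge multiplies (\ref{nusum}) by the unit $e$, and Proposition~\ref{graphs} extends to graphs with multiple edges. We may therefore place any polynomial in $\nu$ on each edge. As $0\leq\nu\leq e<\ell$, one such polynomial is the indicator function $\iota(x,y)$ of the condition $\nu(x,y)=e$. This condition says that $A_x$ is one-dimensional and all its conjugates lie in $A_y$. Lemma~\ref{onecolour} now shows the following.
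\begin{itemize}
\item The sum $\sum_{x'\in\Y_2}\iota(x,x')$ is $1$ if $A_x$ is one-dimensional and $\sigma$-stable, and $0$ otherwise. The $x\in\Y_2$ with this property are in bijection with the $\Fp$-points of $\mathbb{P}(D)$.
\item For two such points, $\iota(x,x')$ is the indicator function of $x=x'$.
\item For three such points with $x\neq x'$, the sum $\sum_{y\in\Y_3}\iota(x,y)\iota(x',y)\iota(x'',y)$ is $1$ if they are collinear, and $0$ otherwise.
\end{itemize}
We may insert any polynomial in these expressions into (\ref{nusum}), using new vertices for the inner sums. So impose any Boolean combination of equalities and collinearities on a tuple of $\Fp$-points of $\mathbb{P}(D)$. The number of solutions, summed over $H_\emptyset$, lies in $\M$. If the conditions require four of the points to form a projective frame, then only the $H_\emptyset$ with $D=\Fq^3$ contributes, and we obtain the number of solutions in $\mathbb{P}^2(\Fp)$.

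It remains to apply von Staudt's constructions. By stratifying $V$ we may assume that it is affine, defined by equations $f=f'$ between polynomials with non-negative integer coefficients. A frame determines affine coordinates in which its points are $(0,0)$, $(1,1)$ and the points at infinity of the two axes. Represent $z\in\Fp$ by the point $(z,z)$ of the affine diagonal. From $z$ and $z'$ we obtain the point $(z,z')$ by intersecting a vertical and a horizontal line.

To construct $zz'+z''$, intersect the line through $(0,0)$ and $(1,z)$ with the line at infinity. Join the result to $(0,z'')$, and intersect with the vertical line through $(z',z')$. Then project horizontally to the diagonal. For all values of $z,z',z''$, each new point is the intersection of two distinct lines, each spanned by two distinct earlier points. It is thus uniquely determined by two collinearity conditions.

Starting from $0$, $1$ and the variables, this operation builds all the polynomials $f$ and $f'$. The equations of $V$ become equalities of points. The number of resulting configurations is
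$$|\mathrm{PGL}_3(\Fp)|\cdot|V(\Fp)|\equiv p_0^3(p_0^2-1)(p_0^3-1)\,|V(\Fp)|.$$
The constant is non-zero modulo $\ell$, because $p_0$ has order $e\geq5$. Hence $|V(\Fp)|$ lies in $\M$, and Theorem~\ref{universal} is proved. \qed

\section{Proof of Theorem~\ref{nonuniform} and Corollary~\ref{nofinite}}\label{proofnonuniform}

Finite uniformity allows an arbitrary partition of the primes, so it is not obvious that a congruence can contradict it. We first show that the partition is severely restricted. For background on the Galois-theoretic facts used here, see \cite{SerreNX}.

Let $\Gamma=\Gal(\overline\Q/\Q)$, and let $\chi$ be the $\ell$-adic cyclotomic character, so that $\chi(\Fr_p)=p$. Let $f(p)=a^*_{p^n}(G)$. Expand (\ref{denef}) in $p^{-s}$ and clear denominators. This gives a non-zero $\Delta\in\Z[X]$ such that $\Delta(p)f(p)$ is an integral combination of functions $p^j|V_i(\Fp)|$. By Grothendieck's trace formula there are continuous $\ell$-adic representations $\rho_\pm$ of $\Gamma$, unramified at almost all primes, with
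\begin{equation}\label{trace}
\Delta(p)f(p)=T(\Fr_p)\quad\text{for almost all }p,\qquad T=\tr\rho_+-\tr\rho_-.
\end{equation}
They are sums of twists, by powers of $\chi$, of the duals of the compactly supported cohomology groups of the $V_i$.

\begin{lemma}\label{galois}
Assume that $f(p)=a^*_{p^n}(G)$ is finitely polynomial. Then there are a finite Galois extension $\Omega/\Q$ and an integer $k\geq1$ with the following property. Let $p\equiv p'\bmod\ell^k$ be sufficiently large primes such that $\Fr_{p'}$ is conjugate to $\Fr_p^{\,u}$ in $\Gal(\Omega/\Q)$, for some $u$ prime to $[\Omega:\Q]$. Then $f(p)\equiv f(p')\bmod\ell$.
\end{lemma}

\begin{proof}
Let $R_1,\dots,R_m\in\Q[X]$ give the values of $f$. Let $\mathbf G$ be the Zariski closure of the image of $\Gamma$ under $(\rho_+,\rho_-,\chi)$. Its group of components is $\Gal(\Omega/\Q)$ for a finite Galois extension $\Omega$, of degree $M$ say. By (\ref{trace}) and Chebotarev's theorem, the function $\prod_i\bigl(T-(\Delta R_i)(\chi)\bigr)$ vanishes on $\mathbf G$. Each component $C$ is irreducible, so $T=(\Delta R_C)(\chi)$ on $C$ for some $R_C$ among the $R_i$. This polynomial is unique, since $\chi$ takes infinitely many values on $C$.

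We claim that $R_{C^u}=R_C$ for $u$ prime to $M$. The polynomial $R_{C^j}$ depends only on $j$ modulo $M$. Fourier expansion gives
$$\Delta R_{C^j}=\sum_{i}\sum_{\omega^M=1}\delta_{i,\omega}\,\omega^jX^i,\qquad\delta_{i,\omega}\in\Q(\mu_M)\subseteq\overline\Q_\ell.$$
Choose $\tau\in\Gamma$ mapping into $C$ such that $z=\chi(\tau)$ has infinite order. Then
$$T(\tau^j)=\sum_{i,\omega}\delta_{i,\omega}(\omega z^i)^j\qquad\text{for all }j\in\Z,$$
and the numbers $\omega z^i$ are distinct. By linear independence of characters, $\delta_{i,\omega}$ is the multiplicity of the eigenvalue $\omega z^i$ in $\rho_+(\tau)$ minus its multiplicity in $\rho_-(\tau)$. In particular it is an integer. The automorphism $\omega\mapsto\omega^u$ of $\Q(\mu_M)$ therefore takes $\Delta R_C$ to $\Delta R_{C^u}$. It also fixes $\Delta R_C\in\Q[X]$, which proves the claim.

So $f(p)=R_C(p)$ and $f(p')=R_C(p')$ for one and the same polynomial $R_C$. Choose $k$ such that all the $\ell^{k-1}R_i$ have $\ell$-integral coefficients.
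\end{proof}

The next lemma lets us pass from one rank to all large ranks.

\begin{lemma}\label{rank}
Fix $c$, $n$ and a prime $p>c$. As a function of $d$, the number $a^*_{p^n}(F_{c,d})$ is a polynomial in $p^d$ of degree at most $\delta=n(n+1)^{c-1}$.
\end{lemma}

\begin{proof}
Let $H$ be a subalgebra of index $p^n$ in the free class-$c$ nilpotent $\Zp$-Lie algebra $\Lambda$ of rank $d$. Put $H^{0}=H$ and $H^{i+1}=\{u\in H^{i}\mid[u,\Lambda]\subseteq H^{i}\}$. By induction and the Jacobi identity, $[H,H^{i}]\subseteq H^{i}$. So $H^{i}/H^{i+1}$ embeds in $\operatorname{Hom}(\Lambda/H,\Lambda/H^{i})$, and $|\Lambda:H^{i+1}|\leq|\Lambda:H^{i}|^{n+1}$. The largest ideal of $\Lambda$ in $H$ is $H^{c-1}$, which thus has index at most $p^\delta$.

Consider the finitely many isomorphism classes of pairs $(Q,Q_0)$, where $Q$ is a Lie ring of class at most $c$ and order dividing $p^\delta$, and $Q_0$ is a subring of index $p^n$ containing no non-zero ideal. If $*$ is $\nor$, take only $Q_0=0$. Then
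$$a^*_{p^n}(F_{c,d})=\sum_{(Q,Q_0)}\frac{|\operatorname{Epi}(\Lambda,Q)|}{|\operatorname{Aut}(Q,Q_0)|}.$$
M\"obius inversion over the subrings $R$ of $Q$ gives $|\operatorname{Epi}(\Lambda,Q)|=\sum_R\mu(R,Q)|R|^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{nonuniform}]
Let $E/\Q$ be an elliptic curve without complex multiplication. By Serre's theorem \cite{Serre72}, $\Gamma$ acts on $E[\ell]$ through the whole of $\mathrm{GL}_2(\Fl)$ for almost all $\ell$. Choose $e,\ell,p_0$ as in Theorem~\ref{universal}, with $\ell$ of this kind. Then
\begin{equation}\label{elliptic}
|E(\Fp)|\equiv\sum_iu_if_i(p)\mod\ell,\qquad f_i(p)=a^*_{p^{n_i}}(F_{c,d_i}),
\end{equation}
for almost all $p\equiv p_0\bmod\ell$. Suppose that all the $f_i$ are finitely polynomial. Choose $\Omega$ and $k$ which serve for all of them in Lemma~\ref{galois}, and enlarge $\Omega$ to contain $\Q(E[\ell])$ and $\mu_{\ell^k}$.

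Put $\alpha=p_0^{(e+1)/2}\in\Fl$, so that $\alpha^2=p_0$ and $\alpha^e=1$. Let $h\in\mathrm{SL}_2(\Fl)$ have order $\ell+1$, and let $\tau\in\Gamma$ act on $E[\ell]$ as $\alpha h$. Then $\chi(\tau)\equiv\det(\alpha h)=p_0\bmod\ell$. Since $e\ell$ is prime to $\ell+1$ and $\ell+1>6$, Dirichlet's theorem gives a prime $u>[\Omega:\Q]$ with
$$u\equiv1\bmod e\ell^k,\qquad u\not\equiv\pm1\bmod(\ell+1).$$
The first condition gives $\chi(\tau^u)\equiv\chi(\tau)\bmod\ell^k$, and shows that $\tau^u$ acts on $E[\ell]$ as $\alpha h^u$. The second gives $\tr h^u\neq\tr h$.

Choose large primes $p,p'$ whose Frobenius classes in $\Gal(\Omega/\Q)$ are those of $\tau$ and $\tau^u$. By Lemma~\ref{galois}, the right side of (\ref{elliptic}) is the same modulo $\ell$ at $p$ and $p'$. But the left side takes the distinct values $1+p_0-\alpha\tr h$ and $1+p_0-\alpha\tr h^u$. This is a contradiction.

So for some $n$ and $d'$ the function $a^*_{p^n}(F_{c,d'})$ is not finitely polynomial. Take any $\delta+1$ ranks $d$. By Lemma~\ref{rank} and Lagrange interpolation at the points $p^d$, this function is a linear combination of the corresponding $a^*_{p^n}(F_{c,d})$, with coefficients which are fixed rational functions of $p$. These $\delta+1$ functions therefore cannot all be finitely polynomial. Hence $a^*_{p^n}(F_{c,d})$ is finitely polynomial for at most $\delta$ values of $d$.
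\end{proof}

\begin{proof}[Proof of Corollary~\ref{nofinite}]
Suppose that finitely many $V_i$ suffice, and fix $e,\ell,p_0$ as in Theorem~\ref{universal}. Let $\rho$ be the sum of $\chi$ and the compactly supported $\ell$-adic cohomology groups of the $V_i$. Choose a prime $m$ at which $\rho$ is unramified. Theorem~\ref{universal} for $\operatorname{Spec}\Z[\sqrt m]$ gives an integer-valued function $f$ such that
$$f(p)\equiv1+\Bigl(\frac mp\Bigr)\mod\ell$$
for almost all $p\equiv p_0\bmod\ell$. By assumption, $f$ satisfies (\ref{trace}) with a function $T$ which factors through $\rho$.

Choose $\tau\in\Gamma$ with $\chi(\tau)\equiv p_0\bmod\ell$ and $\Delta(\chi(\tau))\neq0$. Multiplying by a suitable element of an inertia group at $m$, we find $\tau'$ with $\rho(\tau')=\rho(\tau)$ and $\tau'\sqrt m=-\tau\sqrt m$. The function $T/\Delta(\chi)$ is continuous at $\tau$ and $\tau'$ and has the same value at both. Large primes $p,p'$ with Frobenius elements close to $\tau,\tau'$ therefore satisfy $f(p)\equiv f(p')\bmod\ell$. Their Legendre symbols are opposite, a contradiction.
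\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} P. Belkale and P. Brosnan, \emph{Matroids, motives, and a conjecture of Kontsevich}, Duke Math. J. \textbf{116} (2003), 147--188.

\bibitem{duScount} M. du Sautoy, \emph{Counting $p$-groups and nilpotent groups}, Publ. Math. IH\'ES \textbf{92} (2000), 63--112.

\bibitem{duSec} M. du Sautoy, \emph{A nilpotent group and its elliptic curve: non-uniformity of local zeta functions of groups}, Israel J. Math. \textbf{126} (2001), 269--288.

\bibitem{duSG} M. du Sautoy and F. Grunewald, \emph{Analytic properties of zeta functions and subgroup growth}, Ann. of Math. \textbf{152} (2000), 793--833.

\bibitem{duSL} M. du Sautoy and S. Lee, \emph{Non-PORC ideal counting in two-generator free nilpotent Lie rings}, arXiv:2611.37339 (2026).

\bibitem{GSS} F. J. Grunewald, D. Segal and G. C. Smith, \emph{Subgroups of finite index in nilpotent groups}, Invent. Math. \textbf{93} (1988), 185--223.

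\bibitem{Lazard} M. Lazard, \emph{Sur les groupes nilpotents et les anneaux de Lie}, Ann. Sci. \'Ecole Norm. Sup. \textbf{71} (1954), 101--190.

\bibitem{Ray} A. Ray, \emph{Subrings of $\Z^n$ of prime-power index and modular forms}, arXiv:2612.06372 (2026).

\bibitem{Reut} C. Reutenauer, \emph{Free Lie algebras}, Oxford University Press, 1993.

\bibitem{Serre72} J.-P. Serre, \emph{Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques}, Invent. Math. \textbf{15} (1972), 259--331.

\bibitem{SerreNX} J.-P. Serre, \emph{Lectures on $N_X(p)$}, CRC Press, 2012.

\bibitem{SVV} V. Siconolfi, M. Vantomme and C. Voll, \emph{Subgroup growth in free class-$2$-nilpotent groups}, J. Comb. Algebra \textbf{10} (2026), 375--435.

\bibitem{Voll03} C. Voll, \emph{Zeta functions of nilpotent groups -- singular Pfaffians}, arXiv preprint, September 2003.

\bibitem{Voll04} C. Voll, \emph{Zeta functions of groups and enumeration in Bruhat--Tits buildings}, Amer. J. Math. \textbf{126} (2004), 1005--1032.

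\bibitem{Voll05} C. Voll, \emph{Normal subgroup growth in free class-$2$-nilpotent groups}, Math. Ann. \textbf{332} (2005), 67--79.

\bibitem{VollGuide} C. Voll, \emph{A newcomer's guide to zeta functions of groups and rings}, arXiv:0906.1832 (2009).

\end{thebibliography}

\end{document}
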